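\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,float}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\cell}{\mathfrak{c}}
\numberwithin{equation}{section}

\title{Uniform Weyl bound for trilinear periods via Furstenberg sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi_1,\pi_2,\pi_3$ be cuspidal Hecke eigenforms of level one, each holomorphic or Maass. We prove the Weyl bound for $L(\frac12,\pi_1\otimes\pi_2\otimes\pi_3)$ with all three forms varying, provided that the conductor does not drop. We do the same for $L(\frac12+it,\pi_1\otimes\pi_2)$ with both forms and $t$ varying. The proof does not average over a family. It writes a single period as a trilinear oscillatory integral, and estimates this integral by the Furstenberg set theorem and refined decoupling.
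\end{abstract}

\maketitle
\tableofcontents
\parskip 0.5em

\section{Introduction}\label{sec:intro}

Let $G=\PGL_2(\R)$ and $\Gamma=\PGL_2(\Z)$, and let $\pi_1,\pi_2,\pi_3$ be cuspidal automorphic representations of $\PGL_2$ over $\Q$ of level one. Each $\pi_j$ is generated either by a Maass form of eigenvalue $\frac14+t_j^2$, or by a holomorphic form of weight $k$, in which case we put $t_j=i(k-1)/2$. The trilinear period is the integral over $\Gamma\backslash G$ of a product of three vectors, one from each $\pi_j$. By Watson \cite{Wat} and Ichino \cite{Ich}, its absolute square is proportional to $L(\frac12,\pi_1\otimes\pi_2\otimes\pi_3)$, which is nonnegative.

Put $T=\max_j|t_j|$. The analytic conductor of the $L$-function is
\[
C\sim\prod_{\pm,\pm}(1+|t_1\pm t_2\pm t_3|)^2\lesssim T^8 .
\]
Fix $c_0>0$. We say that the conductor does not drop if
\begin{equation}\label{eqn:nodrop}
|t_1\pm t_2\pm t_3|\ge c_0T\qquad\text{for all four choices of signs.}
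\end{equation}
Then $C\sim T^8$, and the convexity bound is $T^{2+\varepsilon}$. \textit{Implicit constants may depend on $c_0$, but never on the $\pi_j$.}

\begin{thm}[Uniform Weyl bound for triple products]\label{thm:main}
If \eqref{eqn:nodrop} holds, then for every $\varepsilon>0$,
\[
L(\tfrac12,\pi_1\otimes\pi_2\otimes\pi_3)\lesssim_\varepsilon T^{\frac43+\varepsilon}.
\]
Equivalently, the central value is $\lesssim_\varepsilon C^{\frac16+\varepsilon}$.
\end{thm}

\begin{thm}[Uniform Weyl bound for Rankin--Selberg $L$-functions]\label{thm:RS}
Let $t\in\R$ and $T=\max(|t_1|,|t_2|,|t|)$. If \eqref{eqn:nodrop} holds with $t_3=t$, then for every $\varepsilon>0$,
\[
|L(\tfrac12+it,\pi_1\otimes\pi_2)|\lesssim_\varepsilon T^{\frac23+\varepsilon}.
\]
\end{thm}

Suppose that the $\pi_j$ come from $L^2$-normalized Hecke--Maass cusp forms $\varphi_j$. Under \eqref{eqn:nodrop}, Watson's formula, Stirling's formula and \cite{HL} bound $|\int\varphi_1\varphi_2\varphi_3|^2$ by $T^{-2+\varepsilon}$ times the central value. This gives

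\begin{cor}[Decay of triple products]\label{cor:period}
If \eqref{eqn:nodrop} holds, then $|\int\varphi_1\varphi_2\varphi_3|\lesssim_\varepsilon T^{-\frac13+\varepsilon}$, the integral being over the modular surface. In particular, $|\int\varphi^3|\lesssim_\varepsilon t_\varphi^{-\frac13+\varepsilon}$ for every $L^2$-normalized Hecke--Maass cusp form $\varphi$.
\end{cor}

The last exponent is twice the one that follows from Watson's formula, the Weyl bound for $L(\frac12,\varphi)$ and convexity for $L(\frac12,\Sym^3\varphi)$.

Our starting point is the work of Adve, Bonifacio, Kravchuk, Maz\'a\v{c}, Pal, Radcliffe and Rogelberg \cite{ABK}, who obtain the Weyl bound from the conformal bootstrap when $\pi_1,\pi_2$ are fixed holomorphic forms of equal weight. The table lists the closest earlier results. Its last column is the exponent of the conductor, up to $\varepsilon$, when the conductor does not drop.

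\begin{table}[H]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
\textbf{Citation}&\textbf{$L$-value}&\textbf{Allowed to vary}&\textbf{Exponent}\\
\hline\hline
\cite{Ivic}&$L(1/2,\pi_1)$&$\pi_1$&$1/6$\\ \hline
\cite{JM}&$L(1/2+it,\pi_1)$&$\pi_1,t$&$1/6$\\ \hline
\cite{LLY}&$L(1/2,\pi_1\otimes\pi_2)$&$\pi_2$&$1/6$\\ \hline
\cite{BR}&$L(1/2,\pi_1\otimes\pi_2\otimes\pi_3)$&$\pi_3$&$5/24$\\ \hline
\cite{Suv,BJN,ABK}&$L(1/2,\pi_1\otimes\pi_2\otimes\pi_3)$&$\pi_3$&$1/6$\\ \hline
\cite{Xu}&$L(1/2,\pi_1\otimes\pi_2)$&$\pi_1,\pi_2$&$3/16$\\ \hline
\cite{Wang}&$L(1/2,\pi_1\otimes\pi_2)$&$\pi_1,\pi_2$&$1/6$\\ \hline
\textbf{This paper}&$L(1/2+it,\pi_1\otimes\pi_2)$&$\pi_1,\pi_2,t$&$1/6$\\ \hline
\textbf{This paper}&$L(1/2,\pi_1\otimes\pi_2\otimes\pi_3)$&$\pi_1,\pi_2,\pi_3$&$1/6$\\ \hline
\end{tabular}
\end{table}

Amplification also allows several factors to vary, with much smaller savings; see \cite{HMN,Nel}.

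\begin{rem}[Scope]
The theorems are unconditional. In place of the Ramanujan conjecture we use the sixth moment of Hecke eigenvalues. We treat only level one, and we use the Fourier expansion at the cusp, so we do not recover the results of \cite{ABK} for cocompact lattices. We prove nothing when the conductor drops, and we do not go below the Weyl exponent.
\end{rem}

The earlier results in the table come from a moment over a short spectral window. In \cite{ABK}, the crossing equation converts this moment into a dual moment, which is easy to bound because $\pi_1,\pi_2$ are fixed. When they vary, the dual moment involves $L(\frac12,\pi_1\otimes\pi_1\otimes\pi)$ with $\pi$ much smaller than $\pi_1$. These are the $L$-values of quantum unique ergodicity at small scales, and the known bounds for them are too weak.

We therefore estimate one period directly. In the Kirillov model it is a trilinear oscillatory integral of the kind introduced by Christ, Li, Tao and Thiele \cite{CLTT}. Li \cite{Li13} proved that such integrals decay like $T^{-1/6}$ on $L^2$ functions, and Gressman and Xiao \cite{GX} obtained $T^{-1/4}$ on bounded functions. The Weyl bound needs $T^{-1/3}$, for functions that are only known to satisfy a non-concentration condition in phase space. This is Theorem~\ref{thm:trilinear}. Its proof uses two deep results as black boxes: refined decoupling \cite{GIOW}, and the Furstenberg set theorem of Ren and Wang \cite{RW} in the curvilinear form due to Orponen, Py\"or\"al\"a and Yi \cite{OPY}.

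Several ideas are borrowed. Wang and Wu \cite{WW} combined Furstenberg estimates with refined decoupling in restriction theory. Cutting the range of scales into blocks with different Frostman exponents is a standard device in that subject; see \cite{OS}. Our use of microlocalized vectors follows \cite{BR,NV}. Ki \cite{Ki} showed that moments of Hecke eigenvalues and the Fourier expansion suffice to bound $L^4$ norms, and Proposition~\ref{prop:nonconc} is in the same spirit.

\subsection{Organization}

Section~\ref{sec:strategy} states the trilinear estimate and explains its exponent. Section~\ref{sec:main} deduces Theorems~\ref{thm:main} and \ref{thm:RS} from it and from two automorphic propositions, which are proved in Sections~\ref{sec:kernel} and \ref{sec:nonconc}. Sections~\ref{sec:entropy}--\ref{sec:final} prove the trilinear estimate and contain no number theory.

\subsection{Notation}

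We write $X\lesssim Y$ for $X\le O(Y)$, and $X\sim Y$ for $X\lesssim Y\lesssim X$. We write $X\lessapprox Y$ if $X\lesssim_\varepsilon T^\varepsilon Y$ for all $\varepsilon>0$. A quantity is negligible if it is $O_N(T^{-N})$ for all $N$. We put $x_\pm=\max(\pm x,0)$. \textit{We always assume that $T$ is large.}

\section{Strategy and heuristics}\label{sec:strategy}

Fix a real $\chi\in C_c^\infty(-1,1)$ with $\sum_{n\in\Z}\chi(y-n)^2=\frac12$. For each length $\lambda>0$ and slope $s\in\R$, the functions
\begin{equation}\label{eqn:packet}
y\mapsto\lambda^{-\frac12}\chi\Big(\frac{y-x}{\lambda}\Big)e^{iT(\xi(y-x)+\frac12s(y-x)^2)},
\qquad x\in\lambda\Z,\quad \xi\in\frac{\pi}{T\lambda}\Z,
\end{equation}
form a Parseval frame of $L^2(\R)$. When $\lambda=T^{-1/2}$ and $s=0$, we write $\psi_P$ for \eqref{eqn:packet}, where $P=(x,\xi)$. For a finitely supported sequence $c=(c_P)$, define
\[
A_c(P)=\sup_{r\ge T^{-1/2}}\frac1r\sum_{|P'-P|\le r}|c_{P'}|^2,
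\qquad
\|c\|_*=\Big(\sum_P|c_P|^2A_c(P)^2\Big)^{1/6}.
\]
Thus $\|c\|_*\lesssim1$ says that the measure $\sum|c_P|^2\delta_P$ is at least one-dimensional, in an averaged sense.

Let $\Omega\subset\R^2$ be a closed square, let $a$ be smooth and supported in its interior, and let $\phi$ be a smooth real function with
\begin{equation}\label{eqn:nondeg}
|\partial_1\partial_2(\partial_1-\partial_2)\phi|\gtrsim1\quad\text{on }\Omega.
\end{equation}
\textit{Throughout, $x_3=-x_1-x_2$.} Put
\[
\Lambda(f_1,f_2,f_3)=\iint f_1(x_1)f_2(x_2)f_3(x_3)\,e^{-iT\phi(x_1,x_2)}a(x_1,x_2)\,dx_1\,dx_2 .
\]

\begin{thm}[Trilinear estimate]\label{thm:trilinear}
Let $f_j=\sum_{|P|\lesssim1}c_{j,P}\psi_P$ for $j=1,2,3$. Then
\[
|\Lambda(f_1,f_2,f_3)|\lessapprox T^{-\frac13}\|c_1\|_*\|c_2\|_*\|c_3\|_* ,
\]
uniformly for $\phi$ in a bounded subset of $C^\infty(\Omega)$ satisfying \eqref{eqn:nondeg}.
\end{thm}

The rest of this section is motivation only. On a square of side $T^{-1/3}$ the phase is essentially quadratic, and a quadratic in $x_1,x_2$ is a sum of quadratics in $x_1$, $x_2$ and $x_3$ separately. So $\Lambda$ is diagonalized by packets \eqref{eqn:packet} of length $T^{-1/3}$, with slopes depending on the square. In phase space these packets are thin segments. We get $T^{4/3}$ terms, each with coefficient $O(T^{-1/6})$. If the $f_j$ are unit vectors and all their inner products with segments have the average size $T^{-1/2}$, the triangle inequality gives $T^{4/3-1/6-3/2}=T^{-1/3}$.

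The difficulty is that a segment can carry far more than the average mass. This can happen for two reasons. The measure $\sum|c_P|^2\delta_P$ may accumulate along the segment, and the Furstenberg set theorem limits how often this occurs. Or the $\psi_P$ along the segment may interfere constructively, and refined decoupling limits that. The two estimates have to be applied at scales adapted to the $f_j$. We use entropy to keep track of these scales.

\section{Proofs of the Weyl bounds assuming results below}\label{sec:main}

\textit{In Sections~\ref{sec:main}--\ref{sec:nonconc} we also allow $\pi_3=|\cdot|^{it}\boxplus|\cdot|^{-it}$, with $t_3=t\neq0$.} The central value $\mathcal L=L(\frac12,\pi_1\otimes\pi_2\otimes\pi_3)$ is then $|L(\frac12+it,\pi_1\otimes\pi_2)|^2$. \textit{We assume \eqref{eqn:nodrop} and $\mathcal L\ne0$.}

Let $\pi$ be one of the $\pi_j$, with Hecke eigenvalues $\lambda(n)$. Its archimedean component is tempered. We realize it in the Kirillov model $L^2(\R^\times,dy/|y|)$ for the character $e^{ix}$, in which $C_c^\infty(\R^\times)$ consists of smooth vectors. A smooth vector $v$ with Kirillov function $W$ is a function on $\Gamma\backslash G$, normalized by
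\begin{equation}\label{eqn:fourier}
v\begin{pmatrix}y&x\\0&1\end{pmatrix}=(\text{constant term})+\sum_{n\ne0}\frac{\lambda(|n|)}{|n|^{1/2}}W(2\pi ny)e^{2\pi inx}.
\end{equation}
Write $I(v_1,v_2,v_3)=\int_{\Gamma\backslash G}v_1v_2v_3$. With inner products taken in the Kirillov models,
\begin{equation}\label{eqn:ichino}
|I(v_1,v_2,v_3)|^2\sim\mathcal L\int_G\prod_{j=1}^3\langle gv_j,v_j\rangle\,dg,
\end{equation}
with absolute implicit constants. For cuspidal $\pi_3$ this is Ichino's formula \cite{Ich}; the adjoint $L$-values cancel because of the normalization \eqref{eqn:fourier}. For Eisenstein $\pi_3$ it follows from unfolding and \cite[Lemma~3.4.2]{MV}.

\textit{We identify $v$ with the function $x\mapsto|x|^{-1/2}W(Tx)$ in $L^2(\R,dx)$.} In this way each $\psi_P$ with $P=(x,\xi)$ and $|x|\sim1$ is a smooth vector of $\pi$. We write $\psi_P^\pi(g)$ for its value at $g\in\Gamma\backslash G$.

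\begin{prop}[The period is an oscillatory integral]\label{prop:kernel}
There is a square $\Omega$, from a finite list depending only on $c_0$, on which $|x_1|,|x_2|,|x_3|\sim1$ and the following holds. For $v_j\in C_c^\infty(\R^\times)$ with $v_1\otimes v_2$ supported in $\Omega$,
\[
I(v_1,v_2,v_3)=\iint v_1(x_1)v_2(x_2)v_3(x_3)\,\mathcal K(x_1,x_2)\,dx_1\,dx_2,
\]
where
\[
\mathcal K=b\,\big(h_+e^{-iT\phi}+h_-e^{iT\phi}\big)+O(|h_+|/T).
\]
Here $b$ and $\phi$ are real and bounded in $C^\infty(\Omega)$, $b\sim1$, $|\nabla\phi|\sim1$, and $\phi$ satisfies \eqref{eqn:nondeg}. The constants $h_\pm$ satisfy $|h_-|\le|h_+|$ and $\mathcal L\lesssim T|h_+|^2$.
\end{prop}

\begin{prop}[Non-concentration]\label{prop:nonconc}
Let $\mathcal P$ be a set of indices $P=(x,\xi)$ with $|x|\sim1$ and $|\xi|\lesssim1$. Let $g=\left(\begin{smallmatrix}Y&*\\0&1\end{smallmatrix}\right)k$ with $Y\ge\frac12$ and $k$ orthogonal. Then
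\[
T^{-1/2}\psi_P^\pi(g)=c'_P+c''_P\quad(P\in\mathcal P),\qquad\text{with}\qquad\|c'\|_*\lessapprox1.
\]
If $\pi$ is cuspidal then $c''=0$. Otherwise $\|c''\|_*\lesssim Y^{1/2}|\zeta(1+2it)|$.
\end{prop}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:RS}]
Define $\Lambda$ using $\Omega,\phi$ from Proposition~\ref{prop:kernel} and a fixed nonzero $a\ge0$. Let $\mathcal P_j$ consist of those $P=(x,\xi)$ for which $x$ is a value of $x_j$ on $\Omega$ and $|\xi|\le R_j$. Here $R_3=1$, and $R_1=R_2$ is a large constant. Consider
\[
\Sigma=\sum_{P_j\in\mathcal P_j}\overline{\Lambda(\psi_{P_1},\psi_{P_2},\psi_{P_3})}\;I(\psi_{P_1},\psi_{P_2},\psi_{P_3}).
\]
By integration by parts in $\Lambda$, removing the restrictions on $P_1,P_2$ changes $\Sigma$ by a negligible multiple of $|h_+|$. Parseval's identity then turns the sum into
\[
\iint a\,e^{iT\phi}\,\mathcal K\sum_{P_3\in\mathcal P_3}|\psi_{P_3}(x_3)|^2\,dx_1\,dx_2 .
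\]
The inner sum is a constant of size $\sim T$ on the support of $a$. The contribution of $h_-$ is negligible compared with that of $h_+$, because $\nabla\phi\ne0$. Hence $|\Sigma|\sim T|h_+|$.

On the other hand, the definition of $I$ gives
\[
\overline\Sigma=\int_{\Gamma\backslash G}\Lambda(f_{1,g},f_{2,g},f_{3,g})\,dg,
\qquad f_{j,g}=\sum_{P\in\mathcal P_j}\overline{\psi_P^{\pi_j}(g)}\,\psi_P .
\]
If $\pi_3$ is cuspidal, Theorem~\ref{thm:trilinear} and Proposition~\ref{prop:nonconc} show that the integrand is $\lessapprox T^{3/2-1/3}$. So $|h_+|\lessapprox T^{1/6}$ and $\mathcal L\lessapprox T^{4/3}$. This proves Theorem~\ref{thm:main}.

If $\pi_3$ is Eisenstein, split $f_{3,g}$ according to $c'+c''$. Since $Y^{1/2}$ is integrable on a Siegel domain, we get $\mathcal L\lessapprox T^{4/3}(1+|\zeta(1+2it)|)^2$. This proves Theorem~\ref{thm:RS} for $|t|\ge T^{-\varepsilon}$. For smaller $t$, interpolate $L(\frac12+it,\pi_1\otimes\pi_2)$ by a polynomial at the nodes $lT^{-\varepsilon}$, $1\le l\le J$, where \eqref{eqn:nodrop} holds with $c_0/2$. By the convexity bound and Cauchy's estimates, the error is $O_J(T^{O(1)-\varepsilon J})$, and we take $J$ large.
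\end{proof}

\section{The period in the Kirillov model}\label{sec:kernel}

In this section we prove Proposition~\ref{prop:kernel}. Put $\tau_j=(\frac14+t_j^2)/T^2$. We identify the Lie algebra $\mathfrak g$ with the real span of the self-adjoint generators
\[
N=y,\qquad A=-iy\partial_y,\qquad \overline N=-y\partial_y^2-T^2\tau_j/y
\]
of the Kirillov model. For $P=(x,\xi)$, let $\nu_j(P)\in\mathfrak g^*$ take the values $x$, $x\xi$, $x\xi^2-\tau_j/x$ on $N$, $A$, $\overline N$. For $|x|\sim1$, $|\xi|\lesssim1$ and $X\in\mathfrak g$ with $|X|\lesssim1$, differentiation gives
\begin{equation}\label{eqn:microlocal}
(X-T\langle\nu_j(P),X\rangle)\psi_P=T^{1/2}\widetilde\psi_P,
\end{equation}
where $\widetilde\psi_P$ is defined like $\psi_P$, with $\chi$ replaced by a function from a bounded subset of $C_c^\infty(-1,1)$. The identity can be iterated.

\subsection{The kernel}

On $C_c^\infty(\R^\times)^{\otimes3}$, the form $I$ is a distribution in $(y_1,y_2,y_3)$. Invariance under $N$ shows that it has the form $\delta(y_1+y_2+y_3)\,h/(y_1y_2)$. Invariance under $A$ shows that $h$ is homogeneous of degree $0$. Invariance under $\overline N$ then reads
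\[
y_1\partial_1^2h+y_2\partial_2^2h+T^2\Big(\frac{\tau_1}{y_1}+\frac{\tau_2}{y_2}-\frac{\tau_3}{y_1+y_2}\Big)h=0 .
\]
Locally $h$ depends only on $u=y_1/(y_1+y_2)=x_1/(x_1+x_2)$, and the equation becomes
\begin{equation}\label{eqn:ode}
h''+T^2\frac{p(u)}{u^2(1-u)^2}h=0,\qquad p(u)=\tau_1(1-u)+\tau_2u-\tau_3u(1-u).
\end{equation}
The binary quadratic form $Q(x_1,x_2)=(x_1+x_2)^2p(u)$ has discriminant
\begin{equation}\label{eqn:disc}
(\tau_3-\tau_1-\tau_2)^2-4\tau_1\tau_2=T^{-4}\prod_{\pm,\pm}(t_1\pm t_2\pm t_3)+O(T^{-2}),
\end{equation}
which is bounded away from $0$ by \eqref{eqn:nodrop}. If $Q$ is negative definite, then all three forms are holomorphic and their weights are balanced. In that case the root number is $-1$ \cite{Pra}, contrary to $\mathcal L\ne0$. So $Q$ takes positive values.

Where $Q>0$ and $x_1x_2x_3\ne0$, define $\phi=\Phi(u)$ with $\Phi'=\pm\sqrt p/(u(1-u))$. Then
\[
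(\partial_1-\partial_2)\phi=\pm\frac{\sqrt Q}{x_1x_2}.
\]
If $\partial_1\partial_2$ killed this function on an open set, then by homogeneity it would be a linear combination of $1/x_1$ and $1/x_2$. Then $Q$ would be a square, which \eqref{eqn:disc} forbids. So there is a square $\Omega$ on which $p\gtrsim1$, $|x_j|\sim1$ and \eqref{eqn:nondeg} holds. By compactness of the set of $(\tau_1,\tau_2,\tau_3)$, finitely many squares suffice.

There are no turning points on $\Omega$, so the Liouville--Green approximation to \eqref{eqn:ode} gives
\[
h=\sum_\pm h_\pm|\Phi'|^{-1/2}e^{\mp iT\Phi}(1+O(1/T)).
\]
We choose the sign of $\Phi$ so that $|h_-|\le|h_+|$. Since $\mathcal K=\pm|x_3/(x_1x_2)|^{1/2}h$, the kernel has the stated form.

\subsection{The normalization}

It remains to prove $\mathcal L\lesssim T|h_+|^2$. Let $(x_1,x_2)$ be the center of $\Omega$. Put $(\xi_1,\xi_2,\xi_3)=(\partial_1\phi,\partial_2\phi,0)$ and $\nu_j=\nu_j(x_j,\xi_j)$. From $x_1\xi_1=-x_2\xi_2=\pm\sqrt p$ one finds $\nu_1+\nu_2+\nu_3=0$. The invariant form $A^2-N\overline N$ takes the value $\tau_j$ at $\nu_j$. So by \eqref{eqn:disc}, the $\nu_j$ span a nondegenerate plane. It follows that no nonzero nilpotent $X\in\mathfrak g$ annihilates all the $\nu_j$, and that their common stabilizer in $G\cong\mathrm{SO}(2,1)$ is trivial. Both statements hold uniformly, by compactness.

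Let $v_j(x)$ be $T^{1/4}e^{-T(x-x_j)^2/2+iT\xi_jx}$, multiplied by a fixed smooth cutoff to a small neighborhood of $x_j$. The formula for $\mathcal K$ gives
\begin{equation}\label{eqn:gaussupper}
|I(v_1,v_2,v_3)|\lesssim T^{-1/4}|h_+| .
\end{equation}
As in \eqref{eqn:microlocal}, $\|(X-T\langle\nu_j,X\rangle)^lv_j\|\lesssim_l(T^{1/2}|X|)^l$. Comparing the spectral measures of $v_j$ and $gv_j$ for the operator $\Ad(g)X$, we deduce
\[
|\langle gv_j,v_j\rangle|\lesssim_l\Big(1+T^{1/2}\frac{|\langle\nu_j,X-\Ad(g)X\rangle|}{|X|+|\Ad(g)X|}\Big)^{-l}.
\]
For large $g$, take a unit nilpotent $X$ that is strongly contracted by $\Ad(g)$. For bounded $g$, use the triviality of the stabilizer. In both cases we obtain
\[
\prod_j|\langle gv_j,v_j\rangle|\lesssim_l\big(1+T^{1/2}\min(1,\operatorname{dist}(g,1))\big)^{-l}.
\]
By temperedness \cite{CHH}, the product is also $\lesssim T^{O(1)}\Xi(g)^3$, where $\Xi$ is Harish-Chandra's function, and $\Xi^{5/2}$ is integrable. So the complement of a fixed neighborhood of $1$ contributes negligibly to \eqref{eqn:ichino}.

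Near $1$, write $g=\exp(iT^{-1/2}X)$. Remove the factor $e^{iT\xi_jx}$ from $v_j$ and use the variable $q=T^{1/2}(x-x_j)$. Then
\[
T^{-1/2}(X-T\langle\nu_j,X\rangle)=\alpha_j(X)\,q-i\beta_j(X)\,\partial_q+O(T^{-1/2}).
\]
Here $\alpha_j,\beta_j$ are bounded real linear forms, and the error is a differential operator whose coefficients grow at most polynomially in $q$. For bounded $X$, Duhamel's formula gives
\[
\langle gv_j,v_j\rangle=e^{iT^{1/2}\langle\nu_j,X\rangle}\sqrt\pi\,e^{-(\alpha_j(X)^2+\beta_j(X)^2)/4}+o(1).
\]
The phases cancel in the product, since $\sum\nu_j=0$. By dominated convergence, the integral in \eqref{eqn:ichino} is $\gtrsim T^{-3/2}$. With \eqref{eqn:gaussupper}, this gives $\mathcal L\lesssim T|h_+|^2$. \qed

\section{Non-concentration}\label{sec:nonconc}

\begin{lem}[Sixth moment]\label{lem:sixth}
For $1\le X\le T^{O(1)}$ we have $\sum_{n\le X}|\lambda(n)|^6\lessapprox X$.
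\end{lem}

\begin{proof}
By Deligne's bound, only Maass cusp forms need an argument. Let $\alpha_p\ge1$ be the larger absolute value of the Satake parameters, and let $\sigma=1+\varepsilon$. Since $\alpha_p\le p^{7/64}$ \cite{Kim}, the Euler factor of $\sum|\lambda(n)|^6n^{-\sigma}$ is $1+O(\alpha_p^6p^{-\sigma})$. Also $\alpha_p^6\lesssim1+|\lambda(p^3)|^2$. Finally,
\[
\sum_p|\lambda(p^3)|^2p^{-\sigma}\le\log L(\sigma,\Sym^3\pi\times\Sym^3\pi)=o(\log T),
\]
by the automorphy of $\Sym^3\pi$ \cite{KS} and the bound of \cite{Li10} at the edge of the critical strip.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nonconc}]
Apply \eqref{eqn:fourier} to $k\psi_P$. Let $c'$ be the contribution of the sum over $n$, and $c''$ that of the constant term.

Fix a dyadic $r\in[T^{-1/2},1]$ and put $\Delta=rT$. For $l\in\Z$, let $\mathcal P_l$ be the set of $P\in\mathcal P$ with
\[
T\langle\nu(P),\Ad(k^{-1})N\rangle\in[l\Delta,(l+1)\Delta).
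\]
It is empty unless $|l|\Delta\lesssim T$. Put $u_l(y)=1+|y-l\Delta|/\Delta$. We consider two kinds of sets $\mathcal Q\subset\mathcal P$, each with a width $R$. The first is $\mathcal Q=\mathcal P_l$, with $R=T$. The second is a ball of radius $r$ centered at a point of $\mathcal P_l$, with $R=\Delta$.

Let $v=\sum_{P\in\mathcal Q}e_P\psi_P$ with $\sum|e_P|^2=1$, and let $W$ be the Kirillov function of $kv$. The packets $\widetilde\psi_P$ in \eqref{eqn:microlocal} are almost orthogonal. So for some real $\theta$ and every $J$,
\[
\|u_l^JW\|\lesssim_J1,\qquad\|u_l^J(A-\theta)W\|\lesssim_JR .
\]
Apply Sobolev's inequality to $|y|^{-i\theta}W(y)$ on intervals of logarithmic length $(R+|n|)^{-1}$ around the points $2\pi nY$. These intervals have bounded overlap. On each of them $u_l$ varies by a bounded factor, because $R\Delta\ge T$. Writing $u_{l,n}=u_l(2\pi nY)$, we get
\[
\sum_{n\neq0}u_{l,n}^{2J}\frac{|W(2\pi nY)|^2}{R+|n|}\lesssim_J1 .
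\]
By Cauchy--Schwarz in \eqref{eqn:fourier} and duality in $(e_P)$,
\begin{equation}\label{eqn:massbound}
T\sum_{P\in\mathcal Q}|c'_P|^2\lesssim_J\sum_{n\neq0}|\lambda(|n|)|^2\Big(1+\frac R{|n|}\Big)u_{l,n}^{-2J}.
\end{equation}
Since $u_{l,n}\gtrsim|n|/T$, the terms with $|n|>T^2$ are negligible, and we discard them.

Let $\mathcal M$ be the Hardy--Littlewood maximal function on $\Z$ of the truncated sequence $|\lambda(|n|)|^2$. For the first kind of $\mathcal Q$, \eqref{eqn:massbound} gives
\[
\sum_{P\in\mathcal P_l}|c'_P|^2\lesssim\sum_n\frac{|\lambda(|n|)|^2}{|n|}u_{l,n}^{-10}.
\]
For the second kind it gives, for every $P\in\mathcal P_l$ and every $n$,
\[
\frac1r\sum_{|P'-P|\le r}|c'_{P'}|^2\lessapprox1+\frac1\Delta\sum_{n'}|\lambda(|n'|)|^2u_{l,n'}^{-2}\lesssim1+u_{l,n}^2\mathcal M(n).
\]
The last step uses $1+|n-n'|/\Delta\lesssim u_{l,n}u_{l,n'}$. Multiply the first estimate by the square of the second, and sum over $l$ and $r$. This yields
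\[
\|c'\|_*^6\lessapprox1+\sum_{0<|n|\le T^2}\frac{|\lambda(|n|)|^2}{|n|}(1+\mathcal M(n))^2\lessapprox1,
\]
by H\"older's inequality, the maximal inequality in $\ell^3$ and Lemma~\ref{lem:sixth}, applied on dyadic ranges of $n$.

Suppose $\pi$ is Eisenstein. The constant term of $v$ at $g$ is at most $Y^{1/2}|\zeta(1+2it)|\,(|f(k)|+|f^*(k)|)$. Here $f,f^*$ are the images of $v$ in the two unitary induced models, so their norms on the circle are $\sim\|v\|$. If $\mathcal Q$ is a ball of radius $r$, then \eqref{eqn:microlocal} shows that $v$ is an approximate eigenvector of the rotation generator, with error $O(rT)$. Sobolev's inequality on the circle gives $|f(k)|^2+|f^*(k)|^2\lesssim rT$. Hence $\sum_{\mathcal Q}|c''_P|^2\lesssim rY|\zeta(1+2it)|^2$, and the bound for $\|c''\|_*$ follows.
\end{proof}

\section{Reduction of the trilinear estimate to entropy}\label{sec:entropy}

Suppose that Theorem~\ref{thm:trilinear} fails. Then for some $\varepsilon>0$ there is a sequence $T\to\infty$ along which $\|c_j\|_*=1$ and $|\Lambda|\ge T^{-1/3+\varepsilon}$, where $\Lambda=\Lambda(f_1,f_2,f_3)$. \textit{We pass to subsequences freely, and we put $K=T^{1/6}$.} Our aim is the contradiction $\log_K|\Lambda|\le-2+o(1)$.

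By a partition of unity, we may assume that $a$ has small support. By dyadic pigeonholing, we may keep only those $P$ with $A_{c_j}(P)\sim K^{a_j}$, for some bounded $a_j$. Almost orthogonality then gives, for every ball $B$ of radius $r\ge T^{-1/2}$,
\begin{equation}\label{eqn:frostman}
\sum_{P\in B}|\langle f_j,\psi_P\rangle|^2\lesssim K^{a_j}r,
\qquad\|f_j\|^2\lesssim K^{-2a_j}.
\end{equation}

We write $H$ for Shannon entropy divided by $\log K$. A random variable $X$ \emph{determines} $Y$ if $H(Y|X)=o(1)$, and two variables are \emph{equivalent} if each determines the other. To \emph{refine} is to condition on an event of probability $T^{-o(1)}$.

The construction uses an integer $n$ and a small $\eta>0$. For fixed $n$ and $\eta$, all losses in exponents and entropies are $O_n(\eta)+o(1)$. \textit{We let $n\to\infty$ and $\eta\to0$ slowly, with $\eta$ small in terms of $n$, so that the total loss is $o(1)$. We omit these $o(1)$ terms.}

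\subsection{Cells}

For $2\le\alpha\le3$, a \emph{segment of level $\alpha$} is a triple $S=(x,\xi,s)$ as in \eqref{eqn:packet}, with $\lambda=K^{-\alpha}$ and $s\in K^{-(6-2\alpha)}\Z$. Let $\psi_S$ be the corresponding packet. The spacing of $\xi$ is $\pi K^{-(6-\alpha)}$.

Put $(\phi_1,\phi_2,\phi_3)=(\partial_1\phi,\partial_2\phi,0)$ and
\[
s_1=\partial_1^2\phi-\partial_1\partial_2\phi,\qquad s_2=\partial_2^2\phi-\partial_1\partial_2\phi,\qquad s_3=\partial_1\partial_2\phi .
\]
For increments with $h_1+h_2+h_3=0$,
\begin{equation}\label{eqn:taylor}
\phi(x+h)=\phi(x)+\sum_j\big(\phi_j(x)h_j+\tfrac12s_j(x)h_j^2\big)+O(|h|^3).
\end{equation}
Condition \eqref{eqn:nondeg} says that $s_j$ has derivative of size $\sim1$ along the lines on which $x_j$ is constant. In particular, the problem is symmetric in the three indices.

Split $a$ into pieces of diameter $O(K^{-2})$, centered at points $\bar x\in K^{-2}\Z^2$. On each piece, expand $f_j$ in the segments of level $2$ whose slope is nearest to $s_j(\bar x)$. Since $T(K^{-2})^3=1$, the error in \eqref{eqn:taylor} can be absorbed into the amplitude. So the integral attached to three segments $S_j=(x_j,\xi_j,s'_j)$ is $O(K^{-1})$. It is negligible unless $|x_j-\bar x_j|\lesssim K^{-2}$ and the three numbers
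\[
z_j=\xi_j+s'_j(\bar x_j-x_j)-\phi_j(\bar x)
\]
agree to within $T^\eta K^{-4}$. When these conditions hold, we call $\cell=(\bar x,S_1,S_2,S_3)$ a \emph{cell}. By \eqref{eqn:nondeg}, any one of the $S_j$ determines the cell up to $T^{O(\eta)}$ choices. Cells with unbounded $\xi_j$ contribute negligibly.

By pigeonholing, there is a set of cells on which $|\langle f_j,\psi_{S_j}\rangle|^2\sim K^{-\tilde m_j(2)}$ and for which, with $\cell$ uniformly distributed on this set,
\begin{equation}\label{eqn:cellbound}
\log_K|\Lambda|\le-1+H(\cell)-\tfrac12\sum_j\tilde m_j(2).
\end{equation}

\subsection{Chains of segments}

For each $j$ in turn, we define random segments $S_{j,\alpha}$ of levels $\alpha=2,2+\frac1n,\dots,3$, starting from $S_{j,2}=S_j$. We drop $j$ from the notation for the moment.

Suppose that $S=S_\alpha=(x,\xi,s)$ has been defined, with $|\langle f,\psi_S\rangle|^2\sim K^{-\tilde m(\alpha)}$. Put $\alpha'=\alpha+\frac1n$. Let $\bar\xi$ be $\xi$ rounded to a multiple of $K^{-(6-\alpha')}$, and call $\tau=(x,\bar\xi,s)$ the \emph{tube} of $S$. Let $s'$ be the slope of level $\alpha'$ nearest to $s$, except that $s'=0$ if $\alpha'=3$. The \emph{children} of $S$ are the segments $S'=(x',\xi',s')$ of level $\alpha'$ with
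\[
|x'-x|\le2K^{-\alpha},\qquad|\xi'-\bar\xi-s(x'-x)|\le T^\eta K^{-(6-\alpha')}.
\]
They depend only on $\tau$. Up to a negligible error,
\begin{equation}\label{eqn:children}
\langle f,\psi_S\rangle=\sum_{\text{children }S'}\langle f,\psi_{S'}\rangle\langle\psi_{S'},\psi_S\rangle,
\qquad|\langle\psi_{S'},\psi_S\rangle|\lesssim K^{-1/2n}.
\end{equation}

After pigeonholing and refining, we find a set $\mathcal S'$ of segments and a number $J$ with the following properties:
\begin{itemize}
\item $|\langle f,\psi_{S'}\rangle|^2\sim K^{-\tilde m(\alpha')}$ for $S'\in\mathcal S'$;
\item $S$ always has $\sim J$ children in $\mathcal S'$;
\item these children always contribute $\gtrapprox K^{-\tilde m(\alpha)/2}$ in absolute value to \eqref{eqn:children}.
\end{itemize}
Now split $\mathcal S'$ according to the dyadic size $p$ of the probability that $S'$ is a child of $S$, and pigeonhole and refine again. Repeat this until $J$ decreases by a factor less than $T^\eta$, which takes $O(1/\eta)$ rounds. At that point $p\,\#\mathcal S'\lesssim T^\eta J$.

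Let $S_{\alpha'}$ be a uniformly random child of $S$ in $\mathcal S'$. It takes each value with probability $\lessapprox p/J$, so
\begin{equation}\label{eqn:uniform}
H(S_{\alpha'})=\log_K\#\mathcal S'.
\end{equation}
Define $\mu(2)=0$ and $\mu(\alpha')-\mu(\alpha)=\log_KJ$. Upper bounds for probabilities survive refinement, and hence so does \eqref{eqn:uniform}. For the same reason,
\begin{equation}\label{eqn:markov}
H\big(\cell,\ (S_{j,\alpha})_{\alpha\le\alpha_j,\ 1\le j\le3}\big)=H(\cell)+\sum_j\mu_j(\alpha_j)
\end{equation}
for all levels $\alpha_1,\alpha_2,\alpha_3$.

We need the planar case of \cite[Theorem~4.2]{GIOW}.

\begin{thm}[Refined decoupling]\label{thm:decoupling}
Let $u=\sum u_\theta$ be a sum of wave packets at scale $R$ for the parabola, with comparable $L^6$ norms. Thus each $u_\theta$ has Fourier support in an $R^{-1/2}\times R^{-1}$ cap, and is concentrated on a dual $R^{1/2}\times R$ tube. Let $E$ be a union of $R^{1/2}$-squares in a ball of radius $R$, each meeting at most $J$ of the tubes. Then $\|u\|_{L^6(E)}^6\lesssim_\varepsilon R^\varepsilon J^2\sum\|u_\theta\|_6^6$.
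\end{thm}

\begin{lem}[One step]\label{lem:step}
Put $g=\tilde m(\alpha')-\tilde m(\alpha)$ and $\delta\mu=\mu(\alpha')-\mu(\alpha)$. Then
\begin{equation}\label{eqn:step}
g\le2\delta\mu-\tfrac1n,\qquad
H(S_\alpha|\tau)\le\delta\mu-g,\qquad
H(S_\alpha)-H(S_{\alpha'})\le2\delta\mu-3g .
\end{equation}
\end{lem}

\begin{proof}
The first inequality is the triangle inequality in \eqref{eqn:children}. For the second, fix $\tau$. The sum of $\langle f,\psi_{S'}\rangle\psi_{S'}$ over the children in $\mathcal S'$ has squared norm $\lesssim JK^{-\tilde m(\alpha')}$. By Bessel's inequality, $S_\alpha$ takes $\lessapprox JK^{-g}$ values with this tube.

For the third, fix $x$ and $s'$, and let $f'$ be the sum of $\langle f,\psi_{S'}\rangle\psi_{S'}$ over the $S'\in\mathcal S'$ of slope $s'$. Put $\lambda=K^{-\alpha}$ and $R=K^{2/n}$. Regard $\langle f',\psi_{(x,\xi,s)}\rangle$ as a function of the variables $T\lambda\xi$ and $\frac12T\lambda^2(s-s')$, the second of which is $O(R)$. It is the Fourier transform of a measure on a bounded arc of the parabola. Each $S'$ contributes one wave packet at scale $R$, of height $\sim K^{-\tilde m(\alpha')/2}R^{-1/4}$.

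The values of $S_\alpha$ are $\gtrsim1$-separated points in these variables. The $R^{1/2}$-square around each of them meets only packets coming from its children. Apply Theorem~\ref{thm:decoupling} and Bernstein's inequality, and sum over $R$-balls, $x$ and $s'$. We obtain
\[
\#\{\text{values of }S_\alpha\}\,K^{-3\tilde m(\alpha)}\lessapprox J^2\,\#\mathcal S'\,K^{-3\tilde m(\alpha')}.
\]
Now use \eqref{eqn:uniform}.
\end{proof}

The inequalities \eqref{eqn:step} also hold with $g$ replaced by $-\frac1n$, since $H(S_\alpha|\tau)\le\frac1n$ and $H(S_\alpha|S_{\alpha'})\le\frac3n$. So we may replace every $g$ by $\max(g,-\frac1n)$, keeping $\tilde m(3)$ fixed. This can only decrease $\tilde m(2)$, so \eqref{eqn:cellbound} still holds. Since $\delta\mu\le\frac1n$, the function $\tilde m$ is now Lipschitz.

Define
\[
q_j=H(S_{j,3})-\tilde m_j(3),\qquad d_j=a_j-q_j,\qquad m_j(\alpha)=\tilde m_j(\alpha)+q_j,
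\]
and define $F_j$ on $[0,2]$ by
\[
F_j(6-2\alpha)=H(S_{j,\alpha})-m_j(\alpha).
\]
Then $F_j(0)=0$. One may think of $K^{F_j(\beta)}$ as the number of slopes, counted at precision $K^{-\beta}$, in which the mass of $f_j$ is used. By \eqref{eqn:frostman}, we have $d_j\ge0$ and $q_j\le-2a_j$, hence $\frac12q_j\le-\frac13d_j$. So \eqref{eqn:cellbound} gives
\begin{equation}\label{eqn:cellbound2}
\log_K|\Lambda|\le-1+H(\cell)-\tfrac12\sum_jm_j(2)-\tfrac13\sum_jd_j,
\qquad H(\cell)=m_j(2)+F_j(2).
\end{equation}

\subsection{Boxes}

\textit{Relabel so that $F_3(2)$ is the smallest of the $F_j(2)$. From now on $\{i,j\}=\{1,2\}$.} Put $\kappa=\phi_1-\phi_2$, so that $\partial_1\kappa=s_1$, $\partial_2\kappa=-s_2$ and $|\partial_1\partial_2\kappa|\sim1$. Since $a$ has small support, we may extend $\kappa$ from a neighborhood of this support to $\R^2$, keeping $|\partial_1\partial_2\kappa|\sim1$.

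Let $x_j$ now denote the position of the last segment $S_{j,3}$. Using the data $\bar x$ and $z_1$ of the cell, put
\[
\xi_1=z_1+\phi_1(\bar x)+s_1(\bar x)(x_1-\bar x_1),\qquad\xi_2=\xi_1-\kappa(x_1,x_2).
\]
By Taylor's theorem, $\xi_2$ satisfies the analogue of the first formula up to $T^{o(1)}K^{-4}$. Induction along the chain shows that $S_{j,\alpha}=(x,\xi,s)$ satisfies
\begin{equation}\label{eqn:close}
|x-x_j|\lessapprox K^{-\alpha},\quad
|s-s_j(x_1,x_2)|\lessapprox K^{-(6-2\alpha)},\quad
|\xi+s(x_j-x)-\xi_j|\lessapprox K^{-(6-\alpha)}.
\end{equation}

Write $y[\alpha]$ for $y$ rounded to a multiple of $K^{-\alpha}$. Define the \emph{box}
\[
B_1(\alpha,\beta)=B_2(\beta,\alpha)=\Big(x_1[\alpha],\ x_2[\beta],\ \big(\xi_1-\kappa(x_1,x_2[\beta])\big)[\alpha+\beta]\Big).
\]
Replacing the last entry by $(\xi_2+\kappa(x_1[\alpha],x_2))[\alpha+\beta]$ gives an equivalent variable, because the double difference of $\kappa$ is $O(K^{-\alpha-\beta})$. So the definition is symmetric. In the phase plane of $f_j$, the box $B_j(\alpha,\beta)$ is a curved rectangle of length $K^{-\alpha}$ and width $K^{-\alpha-\beta}$. By \eqref{eqn:close}, $S_{j,\alpha}$ is equivalent to $B_j(\alpha,6-2\alpha)$, and $\cell$ is equivalent to $B_j(2,2)$.

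We use the following rule repeatedly:
\begin{equation}\label{eqn:rule}
\big(B_j(\alpha,\beta),\,x_j[\alpha'],\,x_i[\beta']\big)\text{ determines }B_j(\alpha',\beta')\text{ if }\alpha'+\beta'\le\alpha+\beta .
\end{equation}
By symmetry it is enough to check this for $j=1$ and $\beta'\le\beta$. It then holds because $\kappa(x_1,x_2[\beta])-\kappa(x_1,x_2[\beta'])$ has derivative $O(K^{-\beta'})$ in $x_1$.

We refine once more, by pigeonholing the probabilities of the values of boxes and of boxes paired with a rounding of $x_1$ or $x_2$, for parameters in a slowly growing grid. After this, each such variable $X$ is \emph{regular}: with probability $1-o(1)$, the value it takes has probability $K^{-H(X)+o(1)}$. Regularity passes to equivalent variables.

All the entropies and functions above are Lipschitz in their parameters, up to $o(1)$. \textit{We pass to a subsequence along which they converge, and use the same notation for the limits, which are defined for real parameters.}

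Extend $F_j$ to $[0,3]$ by $F_j(v)=F_j(2)+\mu_i(v)$ for $v\ge2$. For $0\le\beta\le2$ and $0\le\alpha\le3-\beta/2$, put
\[
M_j(\alpha,\beta)=H(B_j(\alpha,\beta))-F_j(\beta),\qquad\text{so that}\qquad m_j(\alpha)=M_j(\alpha,6-2\alpha).
\]
One may think of $K^{-M_j}$ as the share of the mass of $f_j$ in the box.

\begin{prop}[Basic inequalities]\label{prop:axioms}
Let $0\le\beta\le2$ and $2\le\gamma\le\gamma'\le3$.
\begin{enumerate}
\item[(a)] $M_j(\alpha,0)\ge\alpha-d_j$ for $0\le\alpha\le3$.
\item[(b)] If $W$ is determined by $(\cell,x_j[\gamma],x_i[3])$, then $H(x_j[\gamma']\,|\,W)\ge\mu_j(\gamma')-\mu_j(\gamma)$.
\item[(c)] $F_j(v)-F_j(\beta)\le H\big(x_i[v]\,|\,B_j(3-\beta/2,\beta)\big)\le v-\beta$ for $\beta\le v\le3$.
\item[(d)] $M_j(\alpha,\beta)\ge m_j(\gamma)-H\big(S_{j,\gamma}\,|\,B_j(\alpha,\beta)\big)$ for $\alpha\le3-\beta/2\le\gamma$.
\item[(e)] $m_j(\gamma)\ge m_j(\gamma')-2(\mu_j(\gamma')-\mu_j(\gamma))+\gamma'-\gamma$.
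\item[(f)] $m_j(\gamma)\ge m_j(\gamma')-(\mu_j(\gamma')-\mu_j(\gamma))+\frac12\big(F_j(6-2\gamma)-F_j(6-2\gamma')\big)$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{eqn:frostman}, $H(S_{j,3}|B_j(\alpha,0))\le a_j-\alpha+\tilde m_j(3)$. This is (a). A child is determined by its parent and its position, so $(\cell,x_j[\gamma])$ is equivalent to the $j$th chain up to level $\gamma$. Hence (b) follows from \eqref{eqn:markov}. Summing the first and third inequalities in \eqref{eqn:step} gives (e) and (f).

For (c) and (d), let $W$ be determined by $S_{j,\gamma}$, and suppose that $W$ determines $x_i[6-2\gamma]$. Consider a step from $\alpha\ge\gamma$ to $\alpha'$. By \eqref{eqn:close}, $(S_{j,\alpha'},W)$ determines the tube $\tau$ of $S_{j,\alpha}$. So (b) and the second inequality in \eqref{eqn:step} give
\[
H(S_{j,\alpha'}|W)=H(\tau|W)+H(S_{j,\alpha'}|\tau,W)\ge H(\tau|W)+\delta\mu\ge H(S_{j,\alpha}|W)+g .
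\]
Summing over steps,
\[
H(S_{j,\gamma}|W)-m_j(\gamma)\le H(S_{j,\gamma'}|W)-m_j(\gamma').
\]
Taking $W=B_j(\alpha,\beta)$, with initial level $3-\beta/2$, gives (d). Taking $W=x_i[v]$, $\gamma=3-v/2$ and $\gamma'=3-\beta/2$ gives the first inequality of (c) for $v\le2$. It extends to $v>2$ by the chain rule and (b). The second inequality of (c) is trivial.
\end{proof}

The following proposition is proved in Section~\ref{sec:final}.

\begin{prop}[Entropy inequality]\label{prop:entropy}
Put $U_j=2F_i(2)-m_j(2)+2$. Then $\min(U_1,U_2)\le\frac23(d_1+d_2)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:trilinear}]
For $j=1,2$, our labeling gives
\[
2H(\cell)-m_1(2)-m_2(2)-m_3(2)=F_i(2)+F_3(2)-m_j(2)\le U_j-2 .
\]
By \eqref{eqn:cellbound2} and Proposition~\ref{prop:entropy}, $\log_K|\Lambda|\le-2$. This is the desired contradiction.
\end{proof}

\section{Consequences of the Furstenberg set theorem}\label{sec:furstenberg}

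A bounded subset $E$ of a metric space is a $(\delta,t,C)$-set if $|E\cap B|_\delta\le Cr^t|E|_\delta$ for all balls $B$ of radius $r\in[\delta,1]$. Here $|\cdot|_\delta$ is the $\delta$-covering number. A family $\mathcal F\subset C^2[-2,2]$ is transversal with constant $\mathfrak T$ if
\[
|f(y)-g(y)|+|f'(y)-g'(y)|\ge\mathfrak T^{-1}\|f-g\|_{C^2}\qquad(f,g\in\mathcal F,\ |y|\le2).
\]

\begin{thm}[{\cite[Theorem~1.11]{OPY}}, extending \cite{RW}]\label{thm:OPY}
Let $\sigma\in(0,1]$, $t\in[0,2]$ and $\mathfrak T,\varepsilon>0$. There is $\varepsilon'>0$ such that the following holds for all small dyadic $\delta$. Let $\mathcal F$ be a nonempty transversal family with constant $\mathfrak T$ in the unit ball of $C^2[-2,2]$, and suppose that $\mathcal F$ is a $(\delta,t,\delta^{-\varepsilon'})$-set. For each $f\in\mathcal F$, let $E_f$ be a $(\delta,\sigma,\delta^{-\varepsilon'})$-set of at least $J\ge1$ dyadic $\delta$-squares in $[-1,1]^2$ that meet the graph of $f$. Then
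\[
\#\bigcup_fE_f\ge J\,\delta^{\varepsilon-\min(t,\,(\sigma+t)/2,\,1)}.
\]
\end{thm}

\begin{lem}[One block of scales]\label{lem:block}
Let $\ell>0$, $\sigma\in(0,1]$ and $t\in[0,2]$. Put $h(v)=H(B_j(v,\beta))$. Suppose that for $0\le v\le\ell$,
\[
h(\alpha+v)-h(\alpha)\ge tv,\qquad H\big(x_i[\beta+v]\,|\,B_j(\alpha+\ell,\beta)\big)\ge\sigma v .
\]
Then
\[
H\big(x_j[\alpha+\ell]\,|\,B_j(\alpha,\beta+\ell)\big)\le h(\alpha+\ell)-h(\alpha)-\ell\min\big(t,\tfrac{\sigma+t}2,1\big).
\]
\end{lem}

\begin{proof}
Take $j=1$. Write $B=B_1(\alpha,\beta)=(x_1^0,x_2^0,\zeta)$, $B'=B_1(\alpha+\ell,\beta)$ and $B''=B_1(\alpha,\beta+\ell)$. Introduce the bounded coordinates
\[
X=K^\alpha(x_1-x_1^0),\qquad Y=K^\beta(x_2-x_2^0),\qquad Z=K^{\alpha+\beta}(\xi_1-\kappa(x_1,x_2^0)-\zeta),
\]
and put
\[
\tilde\kappa(X,Y)=K^{\alpha+\beta}\big(\kappa(x_1,x_2)-\kappa(x_1,x_2^0)-\kappa(x_1^0,x_2)+\kappa(x_1^0,x_2^0)\big).
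\]
This function has bounded derivatives, and $|\partial_X\partial_Y\tilde\kappa|\sim1$. So the functions $Y\mapsto Z-\tilde\kappa(X,Y)$ form a transversal family, bi-Lipschitz to the parameters $(X,Z)$. After division by a constant they lie in the unit ball of $C^2$.

Let $\delta\sim K^{-\ell}$. Given $B$, the $K^{-v}$-square containing $(X,Z)$ is equivalent to $B_1(\alpha+v,\beta)$. Likewise the $\delta$-square containing $(Y,Z-\tilde\kappa(X,Y))$ is equivalent to $B''$. Thus $B'$ is a curve, and $B''$ is a square within $O(\delta)$ of it.

Call an outcome good if these variables, and $B'$ paired with the $K^{-v}$-interval containing $Y$, all take values whose probabilities are as predicted by their entropies, for all $v$ in a fine grid. By regularity, an outcome is good with probability $1-o(1)$. Fix a value of $B$ for which this remains true conditionally. Let $\mathcal F$ be the set of curves given which the outcome is good with probability at least $\frac12$. For $f\in\mathcal F$, let $E_f$ be the set of squares on $f$ that arise from good outcomes.

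The curves in $\mathcal F$ have total conditional probability $1-o(1)$, and they are equally likely up to factors $T^{o(1)}$. So the first hypothesis makes $\mathcal F$ a $(\delta,t,T^{o(1)})$-set. In the same way, the second makes each $E_f$ a $(\delta,\sigma,T^{o(1)})$-set, of size $K^{H(x_2[\beta+\ell]|B')+o(1)}$. The union of the $E_f$ has size at most $K^{H(B''|B)+o(1)}$. Theorem~\ref{thm:OPY} therefore gives
\[
H(B''|B)\ge H(x_2[\beta+\ell]\,|\,B')+\ell\min\big(t,\tfrac{\sigma+t}2,1\big).
\]
By \eqref{eqn:rule}, $(B',x_2[\beta+\ell])$ is equivalent to $(B'',x_1[\alpha+\ell])$. The lemma follows from the chain rule.
\end{proof}

We pass from one block to many by a standard device. Let $h$ be Lipschitz on an interval, and let $\check h$ be its greatest convex minorant. Cut the interval where $\check h'$ crosses a multiple of a small number $\varepsilon$. The cuts can be placed at points where $h=\check h$. On each resulting block $[v,v']$ we have $h(v+u)-h(v)\ge tu$ for $0\le u\le v'-v$, where $t$ is the least slope of $\check h$ on the block. The other slopes on the block are within $\varepsilon$ of $t$. Summing an estimate over these blocks and letting $\varepsilon\to0$ will be called \emph{summing along the convex minorant}.

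\begin{lem}[Many blocks]\label{lem:many}
Let $\beta\le2$ and $\alpha\le\omega\le3-\beta/2$, with $\beta+\omega-\alpha\le3$. Let $\sigma\in(0,1]$, and suppose that
\[
F_j(\beta+v)-F_j(\beta)\ge\sigma v\qquad(0\le v\le\omega-\alpha).
\]
Let $W$ determine $B_j(\alpha,\beta+\omega-\alpha)$. Put $Y(v)=H(x_j[v]\,|\,W)$ and $M(v)=M_j(v,\beta)$. Let $w$ minimize $M(v)-(2-\sigma)v$ on $[\alpha,\omega]$. Then
\begin{align}
Y(\omega)-Y(w)&\le M(\omega)-M(w)-(\omega-w),\label{eqn:dense}\\
2(Y(w)-Y(\gamma))&\le M(w)-\sigma w-\min_{\gamma\le v\le w}(M(v)-\sigma v)\qquad(\alpha\le\gamma\le w).\label{eqn:sparse}
\end{align}
\end{lem}

\begin{proof}
The function $M$ is nondecreasing and $2$-Lipschitz. Let $[v,v']\subset[\alpha,\omega]$. By \eqref{eqn:rule}, $(W,x_j[v])$ determines $B_j(v,\beta+v'-v)$. Hence
\[
Y(v')-Y(v)\le H\big(x_j[v']\,|\,B_j(v,\beta+v'-v)\big).
\]
The second hypothesis of Lemma~\ref{lem:block} holds on this block by Proposition~\ref{prop:axioms}(c), since $B_j(3-\beta/2,\beta)$ determines $B_j(v',\beta)$. Summing along the convex minorant of $M$ on a subinterval, we bound the increment of $Y$ by the integral of $\max(0,\frac12(t-\sigma),t-1)$, where $t$ is the slope of the minorant. On $[w,\omega]$ all slopes are at least $2-\sigma$, which gives \eqref{eqn:dense}. On $[\gamma,w]$ they are at most $2-\sigma$, which gives \eqref{eqn:sparse}.
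\end{proof}

\section{Proof of the entropy inequality}\label{sec:final}

\textit{In this section, \textup{(a)--(f)} refer to Proposition~\ref{prop:axioms}.} Put
\[
\theta_j(v)=F_j(v)-v/3 .
\]
We divide the scales at a minimum point of $\theta_j$. Before that point few slopes are used, and we show that boxes carry little mass. After it the slopes form a set of dimension at least $\frac13$, and we apply Lemma~\ref{lem:many} once more.

\subsection{The mass of a box}

\begin{lem}\label{lem:outer}
For $0\le\beta\le2$ and $0\le\alpha\le3-\beta/2$,
\[
M_j(\alpha,\beta)\ge\alpha+\tfrac23\beta+2\min_{[0,\beta]}\theta_j-d_j .
\]
\end{lem}

\begin{proof}
We drop $j$ from the notation, and put $N(\beta)=\min_{\alpha\le3-\beta/2}(M(\alpha,\beta)-\alpha)$. By (a), $N(0)\ge-d$. If $b\le\beta$, then (d) with $\gamma=3-b/2$ gives $M(\alpha,\beta)\ge M(\alpha,b)$. So $N$ is nondecreasing.

Let $\ell=\beta-b>0$ and $\sigma\in(0,1]$, and suppose that $F(b+v)-F(b)\ge\sigma v$ for $0\le v\le\ell$. We claim that
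\begin{equation}\label{eqn:gain}
N(\beta)\ge N(b)+\tfrac12(1+\sigma)\ell .
\end{equation}
This implies the lemma. Indeed, the slopes $\sigma$ of the convex minorant of $F$ on $[0,\beta]$ are at most $1$ by (c). By \eqref{eqn:gain} when $\sigma>0$, and by monotonicity otherwise, $N$ increases at rate at least $2\min(\sigma,\frac13)$ across the corresponding blocks. The integral of this rate is $\frac23\beta+2\min_{[0,\beta]}\theta$.

To prove the claim, fix $\alpha\le3-\beta/2$ and write $N=N(b)$. We must show that
\[
M(\alpha,\beta)\ge N^*:=N+\alpha+\tfrac12(1+\sigma)\ell .
\]
Apply Lemma~\ref{lem:many} with $b$ in place of $\beta$, with $W=B(\alpha,\beta)$, and with $\omega=\min(\alpha+\ell,3-b/2)$. We keep its notation $Y$, $M(v)$, $w$, and note that $Y(\alpha)=0$. Since $M(v)\ge N+v$, \eqref{eqn:sparse} gives
\begin{equation}\label{eqn:sparse2}
2(Y(w)-Y(v))\le M(w)-\sigma w-N-(1-\sigma)v\qquad(\alpha\le v\le w).
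\end{equation}
Combining the case $v=\alpha$ with \eqref{eqn:dense} and $M(w)\ge N+w$, we obtain
\begin{equation}\label{eqn:tube}
M(\omega)-Y(\omega)\ge N+\omega-\tfrac12(1-\sigma)(w-\alpha).
\end{equation}

Suppose first that $\omega=\alpha+\ell$. Then $(W,x[\omega])$ determines $B(\omega,b)$. So (d) with $\gamma=3-b/2$ gives $M(\alpha,\beta)\ge M(\omega)-Y(\omega)$. This is at least $N^*$, by \eqref{eqn:tube} and $w\le\omega$.

Otherwise $\omega=3-b/2<\alpha+\ell$, and $M(\omega)=m(\omega)$. Put
\[
\gamma=6-\alpha-\beta=2\omega-\alpha-\ell\in[3-\beta/2,\omega),
\]
so that
\[
N^*=N+(1+\sigma)\omega+\tfrac12(1-\sigma)\alpha-\tfrac12(1+\sigma)\gamma .
\]
By \eqref{eqn:rule}, $(W,x[\gamma])$ determines $S_\gamma$. So (d) gives $M(\alpha,\beta)\ge m(\gamma)-Y(\gamma)$. By (b), the increments of $\mu$ on $[\gamma,\omega]$ are at most those of $Y$. Also, $\frac12(F(6-2v)-F(b))\ge\sigma(\omega-v)$ for $v\in[\gamma,\omega]$.

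If $w\le\gamma$, apply (f) on $[\gamma,\omega]$ and then \eqref{eqn:tube}. This gives
\[
M(\alpha,\beta)\ge M(\omega)-Y(\omega)+\sigma(\omega-\gamma)\ge N^* .
\]
If $w>\gamma$, apply (e) on $[\gamma,w]$, (f) on $[w,\omega]$, and \eqref{eqn:dense}. This gives
\[
M(\alpha,\beta)\ge M(w)-Y(w)-(Y(w)-Y(\gamma))+\omega-\gamma+\sigma(\omega-w).
\]
By \eqref{eqn:sparse2} at $v=\alpha$ and at $v=\gamma$, the right hand side is at least
\[
N+\tfrac12(1-\sigma)(\alpha+\gamma)+(1+\sigma)\omega-\gamma=N^* .\qedhere
\]
\end{proof}

\subsection{The remaining scales}

Let $b_j$ minimize $\theta_j$ on $[0,2]$. By symmetry we may assume that $b_1\le b_2$. Put
\[
D_j=-\theta_j(b_j),\qquad E_j=\theta_j(2)-\theta_j(b_j),\qquad D=D_1-D_2,\qquad E=E_2-E_1 .
\]
Let $\omega=3-b_1/2$. The function $\theta_1$ may fall below $\theta_1(b_1)$ on $[2,\omega]$, and we measure this by
\[
e=\max_{2\le v\le\omega}(\theta_1(b_1)-\theta_1(v))_+ .
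\]
Since $F_1$ is nondecreasing on $[2,3]$, we have $e\le(\omega-2)/3=(2-b_1)/6$. Put $\sigma=\frac13-e/(2-b_1)$, with $\sigma=\frac13$ if $e=0$. Then $\sigma\ge\frac16$, and $F_1(v)-F_1(b_1)\ge\sigma(v-b_1)$ for $v\in[b_1,\omega]$.

\begin{lem}\label{lem:inner}
There is $v_0\in[b_2,\omega]$ such that
\[
U_1\le2F_2(b_2)+\tfrac13v_0+\tfrac23b_1-M_1(v_0,b_1)+\tfrac32e+\tfrac12E_+ .
\]
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:many} with $j=1$, $\beta=b_1$, $\alpha=b_2$ and
\[
W=B_2(3-b_2/2,b_2)=B_1(b_2,3-b_2/2).
\]
This is allowed because $b_1+\omega-b_2\le3-b_2/2\le\omega$. Let $v_0$ attain the minimum in \eqref{eqn:sparse} for $\gamma=b_2$. Add \eqref{eqn:dense} and \eqref{eqn:sparse}, and use $(\frac13-\sigma)(\omega-b_1)=\frac32e$. We get
\begin{equation}\label{eqn:inner1}
m_1(\omega)-Y(\omega)-Y(w)\ge M_1(v_0,b_1)+\tfrac13(w-v_0)+\omega-w-\tfrac32e .
\end{equation}
By (c) for the second function,
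\begin{equation}\label{eqn:shading}
Y(v)\ge F_2(v)-F_2(b_2)\qquad(b_2\le v\le\omega).
\end{equation}
We claim that
\begin{equation}\label{eqn:inner2}
m_1(2)-2(F_2(2)-F_2(b_2))\ge m_1(\omega)-Y(\omega)-Y(w)+w-2+\tfrac13(\omega-w)-\tfrac12E_+ .
\end{equation}

Suppose that $w\ge2$. Apply (e) on $[2,w]$ and (f) on $[w,\omega]$. By the minimality of $\theta_1(b_1)$,
\[
m_1(2)\ge m_1(\omega)-2\mu_1(w)-(\mu_1(\omega)-\mu_1(w))+w-2+\tfrac13(\omega-w).
\]
By (b), $\mu_1(\omega)-\mu_1(w)\le Y(\omega)-Y(w)$. By \eqref{eqn:shading}, $F_2(2)-F_2(b_2)+\mu_1(w)\le Y(w)$. These give \eqref{eqn:inner2}.

Suppose that $w<2$. Applying (f) on $[2,\omega]$ gives
\[
m_1(2)\ge m_1(\omega)-\mu_1(\omega)+\tfrac13(\omega-2)+\tfrac12E_1 .
\]
By \eqref{eqn:shading} at $\omega$ and at $w$,
\[
2(F_2(2)-F_2(b_2))+\mu_1(\omega)\le Y(\omega)+Y(w)+F_2(2)-F_2(w).
\]
The increment $F_2(2)-F_2(w)$ is at most $2-w$ by (c), and at most $\frac13(2-w)+E_2$ by the definition of $E_2$. So it is at most their average $\frac23(2-w)+\frac12E_2$. This again gives \eqref{eqn:inner2}.

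The lemma follows from \eqref{eqn:inner1}, \eqref{eqn:inner2} and $\frac43\omega=4-\frac23b_1$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition~\ref{prop:entropy}]
Put $U=\min(U_1,U_2)$. Since $m_1(2)+F_1(2)=m_2(2)+F_2(2)$, we have
\[
U_1-U_2=F_2(2)-F_1(2)=E+D .
\]
Hence $U=U_1-(E+D)_+$. As $E_+\le(E+D)_++D_-$, Lemma~\ref{lem:inner} remains true with $U$ in place of $U_1$ and $D_-$ in place of $E_+$.

We bound $M_1(v_0,b_1)$ from below in two ways. Lemma~\ref{lem:outer} for the first function gives
\[
M_1(v_0,b_1)\ge v_0+\tfrac23b_1-2D_1-d_1 .
\]
Since $B_1(b_2,b_1)=B_2(b_1,b_2)$, the same lemma for the second function gives
\begin{align*}
M_1(v_0,b_1)\ge M_1(b_2,b_1)&=M_2(b_1,b_2)+F_2(b_2)-F_1(b_1)\\
&\ge\tfrac23b_1+b_2-3D_2+D_1-d_2 .
\end{align*}
With $e_0=\frac13(v_0-b_2)\ge0$, we obtain
\begin{align}
U&\le2D-2e_0+\tfrac32e+\tfrac12D_-+d_1,\label{eqn:U1}\\
U&\le-D+e_0+\tfrac32e+\tfrac12D_-+d_2.\label{eqn:U2}
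\end{align}

If $e>0$, there is a third bound. Choose $v\in[2,\omega]$ with $\theta_1(v)=-D_1-e$. By (e) and Lemma~\ref{lem:outer},
\[
m_2(2)\ge m_2(v)-2\mu_2(v)+v-2\ge2+\tfrac23v-2\mu_2(v)-2D_2-d_2 .
\]
Since $F_1(v)=F_1(2)+\mu_2(v)$, this says
\begin{equation}\label{eqn:U3}
U\le U_2\le2\theta_1(v)+2D_2+d_2=-2D-2e+d_2 .
\end{equation}

Now take a convex combination of these bounds, with the following weights.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
\textbf{Case}&\eqref{eqn:U1}&\eqref{eqn:U2}&\eqref{eqn:U3}\\
\hline\hline
$e=0,\ D\ge0$&$1/3$&$2/3$&$0$\\ \hline
$e=0,\ D<0$&$1/2$&$1/2$&$0$\\ \hline
$e>0,\ D\ge0$&$1/2$&$0$&$1/2$\\ \hline
$e>0,\ D<0$&$4/7$&$0$&$3/7$\\ \hline
\end{tabular}
\end{center}
In each case the terms involving $D$, $e$ and $e_0$ have nonpositive sum, and $d_1,d_2$ receive weight at most $\frac23$. Since $d_1,d_2\ge0$, we conclude that $U\le\frac23(d_1+d_2)$.
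\end{proof}

This completes the proof of Theorem~\ref{thm:trilinear}, and hence of Theorems~\ref{thm:main} and \ref{thm:RS}.

\end{document}
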